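\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{barratt}{Barratt Conjecture}
\newtheorem*{barrattcohen}{Barratt--Cohen Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Double loop suspensions and the Barratt conjecture]{Exponents of double loop suspensions, Lie modules and the Barratt conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

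\begin{abstract}
We disprove the Barratt conjecture, and with it the Barratt--Cohen conjecture, at every prime. For each prime power $p^r\neq 2$ and each $k$, we construct a finite suspension whose identity has order $p^r$ and whose homotopy groups contain an element of order $p^{r+k}$. The corresponding statement for maps of order $p^r$ holds without exception. The known logarithmic upper bound is therefore sharp, and we determine the largest order of a double loop map on each stage of Milgram's filtration. The proof combines a trace computation in the Lie module with a realization theorem for smash powers, which is proved using Morava $E$-theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent In 1960, Barratt \cite{Barratt} studied suspensions whose identity map has finite order. He bounded the $p$-torsion in their homotopy groups by a power of $p$ whose exponent grows logarithmically with the degree. The following conjecture predicts that for a double suspension the growth stops after one step.

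\begin{barratt}
If $f\colon \Sigma^2X\to Z$ has order $p^r$ in $[\Sigma^2X,Z]$, then $p^{r+1}$ annihilates the image of $f_*\colon\pi_*(\Sigma^2X)\to\pi_*(Z)$. In particular, if the identity of $\Sigma^2X$ has order $p^r$, then $p^{r+1}\pi_*(\Sigma^2X)=0$.
\end{barratt}

The statement about identity maps is known for odd primary Moore spaces, by work of Cohen, Moore and Neisendorfer \cite{CMN,Neisendorfer}, and for mod $2^r$ Moore spaces with $r\geq 6$, by work of Theriault \cite{Theriault}. Cohen's combinatorial groups \cite{CohenComb} were designed to attack a stronger assertion.

\begin{barrattcohen}
If $f\colon\Sigma^2X\to Z$ has order $p^r$, then $p^{r+1}[\Omega^2f]=0$ in $[\Omega^2\Sigma^2X,\Omega^2Z]$.
\end{barrattcohen}

Both conjectures are listed as open in the recent monograph \cite[Conjecture 7.4.7]{Yang}. In Cohen's approach, $[\Omega f]$ is the image of a distinguished element $\xi$ of a group $\mathfrak h$ under a representation $e_f\colon\mathfrak h\to[J(\Sigma X),\Omega Z]$, where $J$ is the James construction. Using this representation, Grbi\'c and Wu \cite[Theorem 1.3]{GW} proved that $p^rf=0$ implies
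\begin{equation}\label{upper}
p^{r+t}\,[\Omega f|_{J_n(\Sigma X)}]=0\qquad\text{for } n<p^{t+1}.
\end{equation}
They also identified the first obstruction to extending this null homotopy. One then hopes to remove the dependence on $n$ by finding enough relations in $\mathfrak h$ which hold after one more looping. Wu \cite{Wu} found the shuffle relations. Huang and Wu \cite{HW} recovered them from Milgram's model $\mathcal F(X)\simeq\Omega^2\Sigma^2X$, and added secondary relations given by Toda brackets.

We show that both conjectures are false and that the exponent in \eqref{upper} cannot be lowered by looping. Write $P^m(q)=S^{m-1}\cup_q e^m$.

\begin{theorem}[Section \ref{sec:examples}]\label{main}
Let $p$ be a prime and let $r,k\geq1$. There are a finite connected complex $Y$ and an integer $b$ such that, for infinitely many $c$, the inclusion
\[
f\colon \Sigma^cY\longrightarrow \Sigma^{c-1}Y\wedge P^2(p^r)
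\]
has order $p^r$, and $f_*\pi_{p^kc+b}(\Sigma^cY)$ contains an element of order $p^{r+k}$. If $p^r\neq2$, then the identity of $\Sigma^{c-1}Y\wedge P^2(p^r)$ also has order $p^r$.
\end{theorem}

Taking $k=2$ disproves both statements in the Barratt conjecture. The exception $p^r=2$ is unavoidable (Remark \ref{two}). The degree is also optimal up to the constant $b$: by \eqref{upper}, an element of order $p^{r+k}$ cannot occur in the image of $f_*$ in degrees at most $p^kc$ (Remark \ref{range}).

Let $\mathcal F_n(X)$ be the $n$-th stage of the filtration of Milgram's model. On these stages the question posed by the Barratt--Cohen conjecture has an exact answer.

\begin{theorem}[Section \ref{sec:sharp}]\label{sharp}
Let $n\geq1$ and $t=\lfloor\log_pn\rfloor$. As $X$ ranges over connected complexes and $f\colon\Sigma^2X\to Z$ over maps of order $p^r$, the largest order of $\Omega^2f|_{\mathcal F_n(X)}$ is exactly $p^{r+t}$. It is attained with $X$ and $Z$ finite.
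\end{theorem}

\begin{corollary}[Section \ref{sec:sharp}]\label{infinite}
Let $p$ be a prime, $r\geq1$ and $m\geq2$.
\begin{enumerate}
\item If $p^r\neq2$, there is an $m$-fold suspension of finite type whose identity has order $p^r$ and which has no homotopy exponent at $p$.
\item There is a map $f\colon\Sigma^2X\to Z$ of order $p^r$ such that $\Omega^jf$ has infinite order for every $j\geq1$. For this $f$, the element $\xi$ has infinite order in $\mathfrak h/\mathfrak n$ whenever $\mathfrak n$ is a normal subgroup annihilated by $\Omega\circ e_f$.
\end{enumerate}
\end{corollary}

Thus no system of relations of the kind sought in \cite{Wu,HW} can give a uniform bound. Our complexes $Y$ depend on $k$, so we do not obtain a single finite torsion complex without an exponent. Moore's conjecture, which predicts that there is none, is not decided here.

The proof has two parts. The module ${\rm Lie}(n)$ has rank $(n-1)!$, whereas an endomorphism which is a norm from the trivial subgroup has trace divisible by $n!$. We refine this familiar kind of trace argument to produce a universal class of order divisible by $p^{r+k}$ in weight $n=p^k$. This class has coefficients in a finite free $\Sigma_n$-spectrum, and it remains to find that spectrum inside a smash power $\mathbf Y^{\wedge n}$. We do so by attaching cells along monomials in the deformation parameters of a Morava $E$-theory of large height, and then descending to a finite spectrum.

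The paper is organized as follows. Section \ref{sec:lie} constructs the universal class and explains how it is detected by a James--Hopf invariant. Section \ref{sec:real} proves the realization theorem, which is independent of the exponent problem. Section \ref{sec:final} combines the two and deduces the results above.

\section{Lie modules and iterated loop suspensions}\label{sec:lie}

\subsection{Free spectra}
Fix $n\geq2$ and put $G=\Sigma_n$, $\Bbbk=\Z_{(p)}$ and $q=p^r$. Let $\Sp$ be the sphere spectrum, $M$ the mod $q$ Moore spectrum, and $\iota\colon\Sp\to M$ its bottom cell. We work with the $\infty$-category of spectra, and usually omit $\Sigma^\infty$. A \emph{$G$-spectrum} is a functor from $BG$ to spectra, and $D$ denotes Spanier--Whitehead duality.

A $G$-spectrum $T$ is \emph{finite free} if it is built from finitely many cells $\Sigma^jG_+$. The following facts follow by induction on the cells.
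\begin{itemize}
\item $T$ is compact and $DT$ is finite free. If $W$ has finite underlying spectrum, then $T\wedge W$ is finite free.
\item The functor $W\mapsto(T\wedge W)_{hG}$ is a finite iterated extension of shifts of the forgetful functor. In particular, it preserves limits.
\item The norm map gives $\pi_0(W\wedge DT)_{hG}\cong[T,W]^G$.
\end{itemize}
A stable homotopy class is called \emph{homologically essential} if its Hurewicz image in $H_*(-;\Bbbk)$ is nonzero.

\subsection{The James--Hopf invariant}
Put
\[
d=n+1,\qquad e=(d-1)(n-1),\qquad F=F(\R^d,n),
\]
where $F$ is the ordered configuration space. It has the equivariant homotopy type of a finite free $G$-complex. We use the following results of Cohen \cite{Cohen76,Cohen95}. The homology of $F$ is free and lies in degrees $0,d-1,\dots,e$. The top group is ${\rm Lie}(n)$ up to a sign twist, and has a basis of Browder brackets
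\[
[x_{\sigma(1)},[\,\cdots[x_{\sigma(n-1)},x_n]\cdots]],\qquad\sigma\in\Sigma_{n-1}.
\]
Hence
\begin{equation}\label{free}
L=H_e(F;\Bbbk)\quad\text{is free of rank one over }\Bbbk[\Sigma_{n-1}].
\end{equation}
Moreover, the Hurewicz map of $\Omega^d\Sigma^dX$ carries adjoints of Whitehead products to Browder brackets, up to sign.

For connected $X$, the stable splitting of $\Omega^d\Sigma^dX$ \cite{Snaith,CMT} is given by natural James--Hopf maps
\[
\Omega^d\Sigma^dX\longrightarrow\Omega^\infty(F_+\wedge X^{\wedge n})_{hG}.
\]
On the $n$-th filtration of May's model, the adjoint of this map is the projection to the filtration quotient. Let $j_n$ be the induced homomorphism of homotopy groups.

\begin{lemma}\label{hopf}
There are a $G$-spectrum $\partial$, whose underlying spectrum is a wedge of $(n-1)!$ copies of $S^e$, and a $G$-map $\theta\colon\partial\to F_+$ with the following properties.
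\begin{enumerate}
\item The map $\theta$ induces an isomorphism on $H_e(-;\Bbbk)$.
\item Let $X$ be $(c-1)$-connected, $c\geq1$, and let $i<(n+1)c$. For every $y\in\pi_i(\partial\wedge X^{\wedge n})_{hG}$ there is $w\in\pi_i(\Omega^d\Sigma^dX)$ with $j_n(w)=(\theta\wedge1)_*y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Taylor tower of $\Gamma=\Omega^d\Sigma^d$ \cite{Goodwillie3}, which depends only on the values of $\Gamma$ on connected spaces. The $n$-th derivative $\partial_n$ of the identity is a wedge of $(n-1)!$ spheres of dimension $1-n$ \cite{Johnson}. So the $n$-th layer of $\Gamma$ is $\Omega^\infty(\partial\wedge X^{\wedge n})_{hG}$, where $\partial=\Sigma^{-d}\partial_n\wedge(S^d)^{\wedge n}$ has the stated form.

The target of the James--Hopf map is $n$-homogeneous. The map therefore factors through $P_n\Gamma$. By the classification of homogeneous functors, its restriction to the $n$-th layer is induced by a $G$-map $\theta\colon\partial\to F_+$.

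For an $m$-connected space $Z$ with $m\geq1$, the map $Z\to P_n({\rm Id})(Z)$ is $((n+1)m+1)$-connected \cite{Goodwillie2,Goodwillie3}. Taking $Z=\Sigma^dX$ shows that $\Gamma X\to P_n\Gamma X$ is at least $(n+1)c$-connected. We obtain (2) by lifting the image of $y$ in $\pi_iP_n\Gamma X$.

For (1), let $X$ be a wedge of $n$ copies of $S^c$. Let $w\in\pi_{nc+e}\Gamma X$ be adjoint to an iterated Whitehead product which involves each sphere once. It vanishes when any one sphere is collapsed, so it lies in the $n$-th cross effect. The $n$-th cross effect of $P_{n-1}\Gamma$ is trivial. Hence the image of $w$ in $\pi_*P_n\Gamma X$ comes from the layer, and $j_n(w)$ lies in the image of $(\theta\wedge1)_*$. Now take Hurewicz images and project to the wedge summands in which each sphere occurs once. These summands are $\Sigma^{nc}\partial$ and $\Sigma^{nc}F_+$, and we find that every Browder bracket above lies in the image of $\theta_*$. A surjection between free $\Bbbk$-modules of rank $(n-1)!$ is an isomorphism.
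\end{proof}

\subsection{A trace obstruction}
Let $C_q=(\Bbbk\xrightarrow{q}\Bbbk)$, in degrees $1$ and $0$, be the chain complex of $M$. The group $G$ permutes the factors of $C_q^{\otimes n}$ with the Koszul signs. We also write $\iota\colon L\to L\otimes C_q^{\otimes n}$ for the inclusion of degree zero.

\begin{proposition}\label{trace}
If $t$ is an integer and $t\iota=0$ in the derived category of $\Bbbk G$-modules, then $qn$ divides $t$ in $\Bbbk$.
\end{proposition}

\begin{proof}
The complex $L\otimes C_q^{\otimes n}$ has $\Lambda_j=L\otimes\Lambda^j(\Bbbk^n)$ in degree $j$. Its differential is $q\delta$, where $\delta$ is contraction with the sum of the coordinates. For a bounded complex $C$ of $\Bbbk G$-modules, put
\[
\tau(C)=\widehat H^0(G;\Hom_\Bbbk(L,C)).
\]
This Tate hypercohomology group is a homological functor of $C$, and a morphism $L\to C$ in the derived category determines a class in it.

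We first observe that
\begin{equation}\label{killed}
j\cdot\tau(\Lambda_j[i])=0\qquad\text{for } 1\leq j\leq n\text{ and all }i.
\end{equation}
Indeed, $\Hom_\Bbbk(L,\Lambda_j)$ is induced from a sign twist of $\End_\Bbbk(L)$ on $\Sigma_j\times\Sigma_{n-j}$. The stabilizer of the first letter has index $j$ in this subgroup, and $L$ is free over it by \eqref{free}. So \eqref{killed} follows from Shapiro's lemma and the transfer.

For scalars $a_2,\dots,a_n$, consider the complex
\[
C(a_2,\dots,a_n)=\bigl(\Lambda_n\xrightarrow{a_n\delta}\cdots\xrightarrow{a_3\delta}\Lambda_2\xrightarrow{a_2\delta}\Lambda_1\bigr),
\]
with $\Lambda_1$ in degree zero. The map $\delta\colon\Lambda_1\to L$ defines a chain map $\epsilon$ from this complex to $L$. We claim that $\epsilon\colon C(q,\dots,q)\to L$ induces zero on $\tau$.

Put $C^j=C(2,3,\dots,j,1,\dots,1)$. Then $\epsilon$ factors as
\[
C(q,\dots,q)\xrightarrow{g}C^n\xrightarrow{g_n}C^{n-1}\longrightarrow\cdots\xrightarrow{g_2}C^1\xrightarrow{\epsilon}L.
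\]
Here $g$ is multiplication by $q^{i-1}/i!$ on $\Lambda_i$. This scalar lies in $\Bbbk$ because the $p$-adic valuation of $i!$ is at most $i-1$. The map $g_j$ is the identity on $\Lambda_i$ for $i<j$, and is multiplication by $j$ for $i\geq j$.

Suppose that $x\in\tau(C^j)$ comes from the subcomplex with terms $\Lambda_1,\dots,\Lambda_j$. The map $g_j$ respects these subcomplexes and is multiplication by $j$ on their quotient $\Lambda_j[j-1]$. By \eqref{killed}, $g_jx$ comes from the subcomplex with terms $\Lambda_1,\dots,\Lambda_{j-1}$. By descending induction, the image in $\tau(C^1)$ of any class comes from $\tau(\Lambda_1)=0$. This proves the claim.

There is an exact triangle
\[
C(q,\dots,q)\xrightarrow{q\epsilon}L\xrightarrow{\iota}L\otimes C_q^{\otimes n}.
\]
If $t\iota=0$, then $t\cdot{\rm id}_L=q\,\epsilon\phi$ for some morphism $\phi\colon L\to C(q,\dots,q)$. By the claim, $\epsilon\phi$ vanishes in $\widehat H^0(G;\End_\Bbbk L)$. That is, $\epsilon\phi=\sum_{\sigma\in G}\sigma\psi\sigma^{-1}$ for some $\psi\in\End_\Bbbk L$. Taking traces gives
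\[
t\,(n-1)!=q\,n!\,\operatorname{tr}(\psi),
\]
and the proposition follows.
\end{proof}

\subsection{The universal class}\label{sec:universal}
Consider the finite free $G$-spectra
\[
T=D(\partial\wedge F_+),\qquad B=F_+\wedge M^{\wedge n}.
\]
The projection $\partial\wedge F_+\to\partial$ corresponds to a class $\alpha\in\pi_0(\partial\wedge T)_{hG}$. Let $\beta\in\pi_0(B\wedge T)_{hG}$ be its image under $\theta\wedge\iota^{\wedge n}\wedge1$. The spectrum $(B\wedge T)_{hG}$ is finite and rationally trivial, so its homotopy groups are finite.

\begin{corollary}\label{essential}
If $n=p^k$, then $p^{r+k-1}\beta$ is homologically essential.
\end{corollary}

\begin{proof}
By Lemma \ref{hopf}(1), the chain complex of $\partial$ is $L[e]$. The Hurewicz image of $\beta$ is thus the morphism
\[
C_*(F)\otimes L[e]\xrightarrow{\ {\rm aug}\ }L[e]\xrightarrow{\ \iota\ }L[e]\otimes C_q^{\otimes n}\xrightarrow{\theta\otimes1}C_*(F)\otimes C_q^{\otimes n}
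\]
in the derived category of $\Bbbk G$-modules. Recall that $d-1=n$.

The cone of $\theta$ has homology in degrees at most $e-n$, so the fibre of $\theta\otimes1$ has homology in degrees less than $e$. Since $C_*(F)\otimes L[e]$ has homology in degrees at least $e$, composition with $\theta\otimes1$ is injective on morphisms from this object. The cone of the augmentation has homology in degrees greater than $e+n$, while $L[e]\otimes C_q^{\otimes n}$ lies in degrees at most $e+n$. So precomposition with the augmentation is injective too. The Hurewicz image of $\beta$ therefore has the same order as $\iota$, and Proposition \ref{trace} applies.
\end{proof}

\section{Realization in smash powers}\label{sec:real}

\noindent In this section $T$ and $B$ are arbitrary finite free $G$-spectra. Our goal is the following theorem.

\begin{theorem}\label{realize}
Let $\mathcal X\subset\pi_*(B\wedge T)_{hG}$ be a finite set of homologically essential classes. There are a finite spectrum $\mathbf Y$, an integer $\ell$ and a $G$-map
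\[
\gamma\colon\Sigma^\ell T\longrightarrow\mathbf Y^{\wedge n}
\]
such that $(1\wedge\gamma)_*x\neq0$ in $\pi_*(B\wedge\mathbf Y^{\wedge n})_{hG}$ for every $x\in\mathcal X$.
\end{theorem}

We say that a $G$-map out of $\Sigma^\ell T$ \emph{detects} $\mathcal X$ if it has this nonvanishing property. If a composite detects $\mathcal X$, then so does its first map.

\subsection{Labelled complexes}
A \emph{labelling} of a finite simplicial complex $K$ by a finite set $I$ assigns to each simplex $\sigma$ a subset $\lambda(\sigma)\subseteq I$, so that $\lambda(\sigma')\subseteq\lambda(\sigma)$ whenever $\sigma'$ is a face of $\sigma$. Let $K_\lambda\subseteq K^n$ be the union of the cells $\sigma_1\times\cdots\times\sigma_n$ for which $\lambda(\sigma_1),\dots,\lambda(\sigma_n)$ are pairwise disjoint. This is a $G$-subcomplex.

The geometric part of the next lemma is a variant of the theorem of Dochtermann and Schultz \cite{DS} that every finite free $\Sigma_n$-complex is equivalent to the Hom complex from a complete graph to some graph. We give a direct proof of what we need.

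\begin{lemma}\label{label}
Some suspension $\Sigma^\ell T$ is an equivariant retract of $\Sigma^\infty(K_\lambda)_+$ for a labelled complex $K$.
\end{lemma}

\begin{proof}
Applying the Freudenthal theorem to one attaching map at a time, we write $\Sigma^\ell T\simeq\Sigma^\infty T'$, where $T'$ is a finite pointed complex with free $G$-cells. Choose a finite free $G$-complex $J$ whose connectivity exceeds $\dim T'$. The projection $T'\wedge J_+\to T'$ has an equivariant stable section, and $T'\wedge J_+$ is an equivariant stable retract of $(T'\times J)_+$. Replace $T'\times J$ by an equivalent finite simplicial complex $P$ with free action. It suffices to make $P$ an equivariant retract of some $K_\lambda$.

Let $K=P\times_G\{1,\dots,n\}$, an $n$-sheeted cover of $P/G$. Let $\Theta\subset K\times K$ be the compact set of pairs of distinct points in a common fibre. We may identify $P$ equivariantly with the subpolyhedron
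\[
\{(y_1,\dots,y_n)\in K^n\mid (y_i,y_j)\in\Theta\text{ for all }i\neq j\}.
\]
It is an equivariant retract of an invariant open neighbourhood $\mathcal O$.

Fix a metric on $K$, and subdivide $K$ so that its mesh is less than $\varepsilon$. Call vertices $v,v'$ \emph{adjacent} if there is $(y,y')\in\Theta$ with $v$ within $\varepsilon$ of $y$ and $v'$ within $\varepsilon$ of $y'$. For small $\varepsilon$ no vertex is adjacent to itself. Let $I$ be the set of all $\{v,v'\}$ with $v,v'$ not adjacent, including the singletons. Let $\lambda(\sigma)$ consist of those members of $I$ which contain a vertex of $\sigma$.

Then $\lambda(\sigma)\cap\lambda(\sigma')=\emptyset$ if and only if every vertex of $\sigma$ is adjacent to every vertex of $\sigma'$. It follows that $P\subseteq K_\lambda$. It also follows that any two coordinates of a point of $K_\lambda$ are within $2\varepsilon$ of the coordinates of a point of $\Theta$. By compactness, $K_\lambda\subseteq\mathcal O$ for small $\varepsilon$.
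\end{proof}

Fix $\ell$, $K$, $I$ and $\lambda$ as in the lemma, and put $m=|I|$. The images of the elements of $\mathcal X$ in $\pi_*(B\wedge(K_\lambda)_+)_{hG}$ are still homologically essential.

\subsection{Modules over Morava $E$-theory}
Let $s$ be a positive integer, to be chosen large, and put $h=s(m+1)$. Let $E$ be the Morava $E$-theory of the Honda formal group of height $h$ over $\mathbb F_{p^h}$. Thus
\[
E_*=\W[[u_1,\dots,u_{h-1}]][u^{\pm1}],\qquad \W=W(\mathbb F_{p^h}),\quad |u_i|=0,\quad |u|=-2.
\]
Put $u_0=p$ and $\mathfrak m=(u_0,\dots,u_{h-1})$. By the Goerss--Hopkins--Miller theorem \cite{GH}, $E$ is an $E_\infty$-ring on which the extended Morava stabilizer group $\mathbb G$ acts by $E_\infty$-maps. In the standard $p$-typical coordinates, a root of unity $\zeta\in\mathbb F_{p^h}^\times\subset\mathbb G$ acts $\W$-linearly by $u\mapsto\zeta u$ and $u_i\mapsto\zeta^{p^i-1}u_i$; see \cite{DH95}.

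Let $\mu=\mathbb F_{p^s}^\times$ and $A=E^{h\mu}$. Since $|\mu|$ is prime to $p$, we have $A_*=(E_*)^\mu$, and $A$ is a retract of $E$ as an $A$-module. The elements $v_i=u_iu^{1-p^i}$ belong to $A_*$. Let $R$ be the tensor product over $A$ of the cofibres $A/v_i$, for $0<i<h$ with $s\nmid i$. These $v_i$ form a regular sequence on $E_*$, and taking $\mu$-invariants is exact. Hence
\begin{equation}\label{gap}
R_*=\W[[u_s,u_{2s},\dots,u_{ms}]][u^{\pm(p^s-1)}].
\end{equation}
In particular $\pi_iR=0$ for $-2(p^s-1)<i<0$. We use $R$ only as an $A$-module with its map $A\to R$. Rename the elements $u_s,\dots,u_{ms}\in A_0$ as $z_i$, $i\in I$.

We now attach cells along monomials in the $z_i$, in the manner of cellular resolutions \cite{BS} and polyhedral smash products \cite{BBCG}.

\begin{proposition}\label{module}
For large $s$ there are a perfect $A$-module $N$ and a $G$-map $\Sigma^\ell T\to N^{\otimes_An}$ which detects $\mathcal X$.
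\end{proposition}

\begin{proof}
Let $\mathcal I$ be the category of finite sets over $I$, in which a morphism $S\to S'$ is an injection $S'\to S$ over $I$. Under disjoint union, it is the free symmetric monoidal $\infty$-category on an $I$-indexed family of objects with maps to the unit. (For one index, this is the opposite of the monoidal envelope of the operad $E_0$; see \cite[Sections 2.1.3 and 2.2.4]{Lurie}.) The maps $z_i\colon A\to A$ therefore define a symmetric monoidal functor $U$ from $\mathcal I$ to $A$-modules. Each $U(S)$ is equivalent to $A$. On homotopy groups, bijections act as the identity, and deleting an element over $i$ acts as multiplication by $z_i$.

Let $\mathcal K$ be the poset of simplices of $K$, with an arrow from each simplex to each of its faces. Define the perfect module
\[
N=\colim_{\sigma\in\mathcal K}U(\lambda(\sigma)).
\]
Then $N^{\otimes_An}$ is, as a $G$-spectrum, the colimit of the equivariant diagram
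\[
\Psi(\sigma_1,\dots,\sigma_n)=U\bigl(\lambda(\sigma_1)\sqcup\dots\sqcup\lambda(\sigma_n)\bigr)
\]
on $\mathcal K^n$. By an equivariant diagram we mean a functor on the action category $\mathcal K^n\rtimes G$.

Let $\mathcal T\subseteq\mathcal K^n$ be the poset of cells of $K_\lambda$. It is closed under passage to faces. For a spectrum $W$, let $W_{\mathcal T}$ be the left Kan extension of the constant diagram $W$ on $\mathcal T$. It has value $W$ on $\mathcal T$ and value zero elsewhere, and its colimit is $W\wedge(K_\lambda)_+$.

For a tuple in $\mathcal T$, the map $\bigsqcup_j\lambda(\sigma_j)\to I$ is injective. So there is a unique morphism $I\to\bigsqcup_j\lambda(\sigma_j)$ in $\mathcal I$. By uniqueness these morphisms form an equivariant cone. Applying $U$ and the unit $\Sp\to A\simeq U(I)$ gives a map $\eta\colon\Sp_{\mathcal T}\to\Psi$, and hence $G$-maps
\[
\Sigma^\ell T\longrightarrow (K_\lambda)_+\longrightarrow N^{\otimes_An}.
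\]
To show that the composite detects $\mathcal X$, we may replace $\Psi$ by $\Psi_R=\Psi\otimes_AR$.

For $S\in\mathcal I$, let $z^S$ be the product of the variables labelling the elements of $S$. By \eqref{gap}, we can identify $\pi_0(U(S)\otimes_AR)$ with the ideal $z^S\,\W[[z]]$, in such a way that all morphisms act by inclusions. The ideal attached to $(\sigma_1,\dots,\sigma_n)$ contains $z^I$ precisely when the tuple lies in $\mathcal T$. For all other tuples, every element of the ideal has zero coefficient of $z^I$. Taking this coefficient therefore defines a map of equivariant diagrams $H\pi_0\Psi_R\to H\W_{\mathcal T}$.

Since $\Sp_{\mathcal T}$ is connective, $\eta$ lifts to the pointwise connective cover of $\Psi_R$. The composite
\begin{equation}\label{unit}
\Sp_{\mathcal T}\longrightarrow\tau_{\geq0}\Psi_R\longrightarrow H\pi_0\Psi_R\longrightarrow H\W_{\mathcal T}
\end{equation}
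is determined by its effect on $\pi_0$. It sends $1$ to the coefficient of $z^I$ in $z^I$, so it is the unit map.

Apply the exact functor $\mathcal L(-)=(B\wedge\colim(-))_{hG}$. It turns \eqref{unit} into the Hurewicz map of $(B\wedge(K_\lambda)_+)_{hG}$ with coefficients in $\W$. As $\W$ is faithfully flat over $\Bbbk$, every element of $\mathcal X$ has nonzero image in $\pi_*\mathcal L(\tau_{\geq0}\Psi_R)$.

Finally, let $b_0$ be the top dimension of a cell of $B$ plus $n\dim K$. This number does not depend on $s$. The nerve of $\mathcal K^n$ has dimension $n\dim K$, so \eqref{gap} shows that $\mathcal L(\tau_{<0}\Psi_R)$ has no homotopy above degree $b_0-2(p^s-1)$. Consequently
\[
\pi_j\mathcal L(\tau_{\geq0}\Psi_R)\longrightarrow\pi_j\mathcal L(\Psi_R)
\]
is injective for $j\geq b_0-2(p^s-1)$. For large $s$ this range contains the degrees of the images of all elements of $\mathcal X$.
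\end{proof}

Fix such an $s$. For $a\geq1$, let $Q_a$ be the Koszul $E$-module $E/u_0^a\otimes_E\cdots\otimes_EE/u_{h-1}^a$. These modules form the usual tower under $E$. Put $V_a=N\otimes_AQ_a$.

\begin{corollary}\label{torsion}
For large $a$, the induced map $\Sigma^\ell T\to V_a^{\otimes_En}$ detects $\mathcal X$.
\end{corollary}

\begin{proof}
Put $N_E=N\otimes_AE$. Since $A$ is a module retract of $E$, the map to $N_E^{\otimes_En}\simeq N^{\otimes_An}\otimes_AE$ detects $\mathcal X$. Every perfect $E$-module $W$ is complete, that is, $W\simeq\lim_aW\otimes_EQ_a$. Applying this $n$ times and using cofinality of the diagonal in $\mathbb N^n$, we get $N_E^{\otimes_En}\simeq\lim_aV_a^{\otimes_En}$.

The functor $(B\wedge-)_{hG}$ preserves this limit. Each homotopy group of $(B\wedge V_a^{\otimes_En})_{hG}$ is finite, being a finitely generated $E_0$-module killed by a power of $\mathfrak m$. So there is no $\lim^1$ term, and a nonzero class in the limit is nonzero at every sufficiently late stage.
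\end{proof}

\subsection{Descent to a finite spectrum}
Fix such an $a$ and write $V=V_a$. We must pass from tensor powers over $E$ to smash powers over $\Sp$. This is possible because $E$ is a pro-Galois extension of the $K(h)$-local sphere \cite{DH04,Rognes}. The precise input is as follows. For $\mathcal E=L_{K(h)}(E^{\wedge n})$, there is an isomorphism of algebras over the first copy of $E_*$,
\begin{equation}\label{functions}
\pi_*\mathcal E\cong{\rm Map}^{\rm cts}(\mathbb G^{n-1},E_*),
\end{equation}
under which the multiplication $\mathcal E\to E$ is evaluation at the identity \cite{DH04,Hovey}. We also use that the $K(h)$-localization of an $E$-module is its derived $\mathfrak m$-adic completion; see \cite{HS}.

\begin{lemma}\label{descent}
Every $G$-map from a finite free $G$-spectrum to $V^{\otimes_En}$ lifts along the natural map $V^{\wedge n}\to V^{\otimes_En}$.
\end{lemma}

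\begin{proof}
The group $G$ acts on the $E_\infty$-ring $\mathcal E$, and multiplication is equivariant for the trivial action on $E$. By \eqref{functions}, the idempotents of $\pi_0\mathcal E$ which map to $1\in E_0$ are the characteristic functions of the open and closed neighbourhoods of the identity. The $G$-invariant ones are cofinal, since an idempotent can be replaced by the product of its translates. Each such invariant idempotent $\chi$ gives a $G$-equivariant splitting
\[
\mathcal E\simeq\mathcal E[\chi^{-1}]\times\mathcal E[(1-\chi)^{-1}].
\]
Form the filtered colimit $\mathcal E'=\colim_\chi\mathcal E[\chi^{-1}]$ in spectra. We have equivariant maps
\[
E^{\wedge n}\longrightarrow\mathcal E\longrightarrow\mathcal E'\longrightarrow E.
\]

The first and third maps become equivalences after applying $Q_1\otimes_E-$, where $E$ acts through the first factor. For the first map this is because it is a completion. For the third, $u_0,\dots,u_{h-1}$ is a regular sequence on the ring \eqref{functions}, and the quotient is the ring of locally constant functions with values in $E_*/\mathfrak m$. The germs of these functions at the identity form $E_*/\mathfrak m$.

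The module $V$ is perfect, and it lies in the thick subcategory generated by $Q_1$. So the $E^{\wedge n}$-module $V^{\wedge n}$ lies in the thick subcategory generated by $Q_1\wedge E^{\wedge(n-1)}$. Hence the same two maps become equivalences after applying $V^{\wedge n}\otimes_{E^{\wedge n}}-$. We conclude that
\[
V^{\otimes_En}\simeq\colim_\chi\, V^{\wedge n}[\chi^{-1}]
\]
as $G$-spectra under $V^{\wedge n}$, and that each map $V^{\wedge n}\to V^{\wedge n}[\chi^{-1}]$ has an equivariant section. A map from a compact object factors through one stage of the colimit, and therefore lifts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
By Corollary \ref{torsion} and Lemma \ref{descent}, there is a $G$-map $\Sigma^\ell T\to V^{\wedge n}$ which detects $\mathcal X$. Write the underlying spectrum of $V$ as a filtered colimit of finite spectra. Smash powers preserve filtered colimits and $\Sigma^\ell T$ is compact. The map therefore factors equivariantly through $\mathbf Y^{\wedge n}$ for some finite spectrum $\mathbf Y$.
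\end{proof}

\section{Counterexamples and Cohen groups}\label{sec:final}

\subsection{The finite examples}\label{sec:examples}
Take $n=p^k$, and let $T$, $B$, $\alpha$ and $\beta$ be as in Section \ref{sec:universal}. To apply Lemma \ref{hopf}, we have to suspend $\mathbf Y$ many times without losing the class. We use James periodicity for this purpose.

\begin{lemma}\label{periodic}
There are a finite spectrum $\mathbf Y$ and integers $\ell$ and $a_0\geq1$ with the following property. For every positive multiple $a$ of $a_0$, there is a class
\[
y_a\in\pi_{\ell+an}\bigl(\partial\wedge(\Sigma^a\mathbf Y)^{\wedge n}\bigr)_{hG}
\]
whose image in $\pi_{\ell+an}\bigl(F_+\wedge(\Sigma^a\mathbf Y\wedge M)^{\wedge n}\bigr)_{hG}$, under the map induced by $\theta$ and $\iota$, is not killed by $p^{r+k-1}$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{realize} to the set $\mathcal X$ of \emph{all} homologically essential elements of the finite group $\pi_0(B\wedge T)_{hG}$. This gives $\gamma\colon\Sigma^\ell T\to\mathbf Y^{\wedge n}$.

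Let $\rho=\R^n$ be the permutation representation. The bundle $F\times_G\rho\to F/G$ becomes trivial on a finite cover, and its base has the homotopy type of a finite complex. It thus has finite order $a_0$ in reduced real $K$-theory. If $a_0$ divides $a$, then $F_+\wedge S^{a\rho}\simeq\Sigma^{an}F_+$ as $G$-spectra. Dualizing gives the same periodicity for $DF_+$. So there are equivalences
\[
\phi_B\colon B\wedge S^{a\rho}\simeq\Sigma^{an}B,\qquad \phi_T\colon T\wedge S^{a\rho}\simeq\Sigma^{an}T.
\]
Define
\[
\gamma_a\colon\Sigma^{\ell+an}T\xrightarrow{\phi_T^{-1}}\Sigma^\ell T\wedge S^{a\rho}\xrightarrow{\gamma\wedge1}\mathbf Y^{\wedge n}\wedge S^{a\rho}\simeq(\Sigma^a\mathbf Y)^{\wedge n}.
\]
The equivalence $\phi_B$ identifies $(1_B\wedge\gamma_a)_{hG}$ with $\Sigma^{an}(1_B\wedge\gamma)_{hG}$ preceded by a self-equivalence of $\Sigma^{\ell+an}(B\wedge T)_{hG}$. A self-equivalence permutes the homologically essential classes, so $\gamma_a$ also detects $\mathcal X$.

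Put $y_a=(1\wedge\gamma_a)_*\alpha$. Its image under the map in the statement is $(1\wedge\gamma_a)_*\beta$, and $p^{r+k-1}\beta\in\mathcal X$ by Corollary \ref{essential}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{periodic} remains true if we add a wedge summand $\Sp$ to $\mathbf Y$, and we do so. Choose a finite connected complex $Y$ with $\Sigma^\infty Y\simeq\Sigma^{a_1}\mathbf Y$ for some $a_1$. For a large multiple $a$ of $a_0$, put
\[
X=\Sigma^{a-a_1}Y,\qquad X'=\Sigma^{a-a_1-1}Y\wedge P^2(q),\qquad c=a-a_1+d.
\]
The inclusion $X\to X'$ stabilizes to $1\wedge\iota\colon\Sigma^a\mathbf Y\to\Sigma^a\mathbf Y\wedge M$. Its $d$-fold suspension is the map $f$ of the theorem.

The space $X$ is $(a-a_1)$-connected, and $\ell+an<(n+1)(a-a_1+1)$ for large $a$. By Lemma \ref{hopf}(2), there is
\[
w\in\pi_{\ell+an}(\Omega^d\Sigma^dX)=\pi_{nc+b}(\Sigma^cY),\qquad b=\ell+d+n(a_1-d),
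\]
such that $j_n(w)=(\theta\wedge1)_*y_a$. By naturality of $j_n$ with respect to $X\to X'$, the class $j_n(f_*w)$ is the image of $y_a$ considered in Lemma \ref{periodic}. Hence $p^{r+k-1}f_*w\neq0$. The target of $f$ is simply connected and its reduced homology groups are finite $p$-groups, so its homotopy groups are finite $p$-groups. A suitable multiple of $f_*w$ therefore has order exactly $p^{r+k}$.

The bottom cell of a mod $q$ Moore space has order $q$, so $qf=0$. The order of $f$ is exactly $q$, as one sees in homology from the sphere summand of $\mathbf Y$. If $q\neq2$, the identity of $P^j(q)$ has order $q$ for large $j$ \cite{Toda}. So $q$ kills the identity of $\Sigma^{c-1}Y\wedge P^2(q)$ for large $c$, and no smaller positive integer does, since $f$ has order $q$.
\end{proof}

\begin{remark}\label{two}
No suspension $Z$ with nonzero reduced mod $2$ cohomology has an identity of order $2$ (compare \cite{Toda}). Otherwise $Z\wedge M\simeq Z\vee\Sigma Z$ stably, where $q=2$. Let $j$ be the lowest degree with $\widetilde H^j(Z;\mathbb F_2)\neq0$. By instability there is a largest $i\geq0$ for which $Sq^i$ is nonzero on this group. The Cartan formula shows that $Sq^{i+1}$ is nonzero on $\widetilde H^j(Z\wedge M;\mathbb F_2)$, whereas it vanishes on $\widetilde H^j(Z\vee\Sigma Z;\mathbb F_2)$.
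\end{remark}

\begin{remark}\label{range}
Suppose that $X$ is $(c-2)$-connected, $c\geq2$, and that $f\colon\Sigma^2X\to Z$ satisfies $p^rf=0$. The inclusion $J_{p^k-1}(\Sigma X)\to J(\Sigma X)$ is $(p^kc-1)$-connected. So \eqref{upper} gives
\[
p^{r+k-1}f_*\pi_i(\Sigma^2X)=0\qquad\text{for } i\leq p^kc.
\]
This applies to $X=\Sigma^{c-2}Y$. Theorem \ref{main} shows that the bound fails at $i=p^kc+b$, with $b$ independent of $c$.
\end{remark}

\subsection{Milgram's filtration and relations in Cohen groups}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{sharp}]
The evaluation map can be chosen to carry $\Sigma\mathcal F_n(X)$ into $J_n(\Sigma X)$ \cite[Section 4.1]{HW}. Thus $\Omega^2f|_{\mathcal F_n(X)}$ is the image of $\Omega f|_{J_n(\Sigma X)}$ under the homomorphism
\[
[J_n(\Sigma X),\Omega Z]\longrightarrow[\Sigma\mathcal F_n(X),\Omega Z]\cong[\mathcal F_n(X),\Omega^2Z].
\]
It is killed by $p^{r+t}$, by \eqref{upper}.

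If $t=0$, the bound is attained by the bottom cell of a Moore space. If $t\geq1$, take $f$ from Theorem \ref{main} with $k=t$, and put $X=\Sigma^{c-2}Y$. The inclusion $\mathcal F_n(X)\to\mathcal F(X)$ is $((n+1)(c-1)-1)$-connected. Since $n\geq p^t$, it is surjective on $\pi_{p^tc+b-2}$ for large $c$. So the image of $\Omega^2f|_{\mathcal F_n(X)}$ on homotopy groups contains an element of order $p^{r+t}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
For each $k$ choose a map as in Theorem \ref{main}, with $c=c_k>m+k$, and let $f$ be the wedge of these maps. Its source and target are $m$-fold suspensions of finite type. The map $f$ has order $p^r$, and so does the identity of its target if $p^r\neq2$. Each wedge summand is a retract. Hence the image of $f_*$ contains elements of arbitrarily large $p$-power order in arbitrarily large degrees. This proves (1), and shows that every $\Omega^jf$ has infinite order.

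Finally, $\xi$ is the element of $\mathfrak h$ given by the words $x_1x_2\cdots x_n$, and $e_f(\xi)=[\Omega f]$. If $\xi^t\in\mathfrak n$, then $t[\Omega^2f]=0$, and so $t=0$.
\end{proof}

\end{document}
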